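\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{lem}{Lemma}
\newtheorem{clm}{Claim}[section]
\newtheorem{fact}{Fact}
\newtheorem{conj}{Conjecture}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}

\begin{document}

\title{On the Alon--McDiarmid--Molloy Conjecture on arc-disjoint cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A digraph is $r$-regular if all its in-degrees and out-degrees equal $r$. Alon, McDiarmid and Molloy [J. Graph Theory 22 (1996) 231--237] conjectured that every $r$-regular digraph contains $\binom{r+1}{2}$ arc-disjoint cycles. We prove that there is an absolute constant $n_0$ such that the conjecture holds, for every $r$, for all digraphs of order at least $n_0$. In particular, it holds for all $r\ge n_0$. We also prove its fractional version for all orders and degrees.

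The number $\binom{r+1}{2}$ is best possible for every order and degree. Earlier results give only $(\frac14-o(1))r^2$ cycles.
\end{abstract}

\section{Introduction}

A \emph{digraph} is finite and has no loops or parallel arcs, but it may contain \emph{digons}, that is, cycles of length two. A \emph{multidigraph} may have loops and parallel arcs. Paths and cycles are directed, and other terminology follows \cite{BG}. A multidigraph is \emph{Eulerian} if $d^+(v)=d^-(v)$ for every vertex $v$; it need not be connected. It is \emph{$r$-regular} if all these degrees equal $r$.

Let $\nu(G)$ be the maximum number of arc-disjoint cycles in $G$. A \emph{fractional packing} gives non-negative weights to the cycles so that the cycles through any arc have total weight at most one. The largest total weight of a fractional packing is denoted by $\nu^*(G)$.

\medskip
In 1996, Alon, McDiarmid and Molloy posed the following conjecture and verified it for $r\le3$.

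\begin{conj}[\cite{AMM}]\label{conj}
Every $r$-regular digraph contains $\binom{r+1}{2}$ arc-disjoint cycles.
\end{conj}

They also proved a lower bound $cr^2$ with a small constant $c>0$. Better constants have come from vertex-disjoint cycles, since deleting the arcs of such a family lowers each out-degree by at most one. Alon \cite{Alon} showed that minimum out-degree $64k$ forces $k$ vertex-disjoint cycles, and Buci\'c \cite{Bucic} reduced this to $18k$. Recently, Bang-Jensen, Wang and Wang obtained the asymptotically optimal bound.

\begin{Thm}[\cite{BWW}]\label{bww}
Every digraph of minimum out-degree at least $(2+o(1))k$ contains $k$ vertex-disjoint cycles.
\end{Thm}

Repeated use of Theorem \ref{bww} gives $(\frac14-o(1))r^2$ arc-disjoint cycles. Since the constant $2$ is sharp, this route cannot reach Conjecture \ref{conj}. On the covering side, Huang, Ma, Shapira, Sudakov and Yuster \cite{HMSSY} proved that at least $\frac{m^2}{2n^2}+\frac{m}{2n}$ arcs are needed to meet all cycles of an Eulerian digraph with $n$ vertices and $m$ arcs. Our first result strengthens their theorem and gives the fractional version of the conjecture.

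\begin{thm}\label{frac}
Every Eulerian digraph $D$ of order $n$ satisfies $\nu^*(D)\ge\frac1n\sum_v\binom{d^-(v)+1}{2}$.
\end{thm}

Our main result is the following.

\begin{thm}\label{main}
There is a constant $n_0$ such that, for every $r$, every $r$-regular digraph of order at least $n_0$ contains $\binom{r+1}{2}$ arc-disjoint cycles.
\end{thm}

Thus Conjecture \ref{conj} holds for all $r\ge n_0$, and only finitely many digraphs remain undecided. We do not compute $n_0$. Bounded degrees need a separate argument, so we state that case on its own.

\begin{thm}\label{fixed}
For each fixed $r$, Conjecture \ref{conj} holds for all $r$-regular digraphs of sufficiently large order.
\end{thm}

Table \ref{tab} lists the bounds for an $r$-regular digraph.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
quantity & lower bound & source\\
\hline\hline
arcs meeting all cycles & $r(r+1)/2$ & \cite{HMSSY}\\
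\hline
$\nu^*$ & $r(r+1)/2$ & Theorem \ref{frac}\\
\hline
$\nu$ & $r(r+1)/2$ for $r\le 3$ & \cite{AMM}\\
$\nu$ & $(1/4-o(1))r^2$ & Theorem \ref{bww}\\
$\nu$ & $r(r+1)/2$ for order at least $n_0$ & Theorem \ref{main}\\
\hline
\end{tabular}
\caption{Earlier and new bounds.}\label{tab}
\end{table}

Our basic count resembles the double counting behind the key lemma of Wang and Yan \cite[Lemma 3]{WY} on cycle-factors. They sum a local inequality over all arcs and evaluate the sum by counting pairs of arcs that meet at a vertex. We sum the triangle inequality of a weighted distance, and average over the root of the distance as in \cite{BWW}. The count gives Theorem \ref{frac}. Its near-equality case shows that a counterexample contains a part resembling a power of a path or cycle, and the same count is used again in the exact analysis of that structure.

Section \ref{prep} reduces Theorem \ref{main} to Theorem \ref{fixed} and a statement about large degrees (Theorem \ref{large}). Section \ref{lemmas} contains the lemmas. Theorem \ref{large} is proved in Section \ref{proof}, and Theorems \ref{frac} and \ref{fixed} in Section \ref{rest}. Section \ref{remark} deals with sharpness.

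\section{Preparation}\label{prep}

We write $e(X,Y)$ for the number of arcs from $X$ to $Y$, and $d^+(X)$ for the number of arcs leaving $X$. In an Eulerian multidigraph, equally many arcs enter $X$. Let $C_n^r$ be the digraph on $\mathbb Z_n$ with the arcs $i(i+t)$ for $1\le t\le r$. Three vertices form a \emph{transitive triple} if they induce a transitive tournament. For a digraph $H$, let $b(H)$ be the sum, over all $v$, of the numbers of non-transitive triples in $N^-(v)$ and in $N^+(v)$.

To \emph{split off} a trail from $u$ to $v$ is to replace its arcs by one new arc $uv$. To split off a vertex is to pair its in-arcs with its out-arcs and split off all the pairs. These operations keep a multidigraph Eulerian. They do not increase $\nu$, since every closed trail contains a cycle.

\begin{fact}\label{digon}
If $G'$ is obtained from $G$ by deleting the two arcs of a digon, then $\nu(G)=\nu(G')+1$ and $\nu^*(G)=\nu^*(G')+1$.
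\end{fact}

Indeed, if two cycles of a packing use $uv$ and $vu$ respectively, we may replace them by the digon and a cycle in the rest of their union. If just one of these arcs is used, we replace its cycle by the digon. The same exchanges apply to fractional weights.

Let $D$ be $r$-regular of order $n$, and let $\overline D$ be its complement, which is $s$-regular with $s=n-1-r$. After all digons are deleted, $D$ and $\overline D$ are reverses of each other. Moreover, $D$ has $\binom n2-ns$ more digons than $\overline D$. By Fact \ref{digon},
\[
\nu(D)-\binom{r+1}{2}=\nu(\overline D)-\binom{s+1}{2}.
\]
So we may assume that $n\ge2r+1$, and Theorem \ref{main} follows from Theorem \ref{fixed} and the next statement.

\begin{thm}\label{large}
If $r$ is sufficiently large and $D$ is an $r$-regular digraph of order $n\ge2r+1$, then $\nu(D)\ge\binom{r+1}{2}$.
\end{thm}

We shall use the following results.

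\begin{Thm}[\cite{CSS,FKS}]\label{fas}
Let $\ell\ge3$. A digraph with $\gamma$ non-adjacent pairs and no cycle of length at most $\ell$ can be made acyclic by deleting at most $\min\{\gamma,800\gamma/\ell^2\}$ arcs.
\end{Thm}

\begin{Thm}[\cite{Kahn}]\label{kahn}
For all $\ell$ and $\eps>0$ there is $p>0$ with the following property. Suppose that a hypergraph with edges of size at most $\ell$ has a fractional matching of total weight $t$, in which the edges containing any two given vertices have total weight at most $p$. Then it has a matching of size at least $(1-\eps)t$.
\end{Thm}

\begin{Thm}[\cite{BKLOT,BD}]\label{latin}
Let $q$ be sufficiently large. Consider a tripartite graph with three classes of size $q$, in which each vertex has the same number of neighbours in the two other classes, this number being at least $0.98q$. Then its edges can be partitioned into triangles.
\end{Thm}

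\begin{Thm}[\cite{FS}]\label{trans}
A tournament of order $r$ with $o(r^3)$ cyclic triangles has an ordering with $o(r^2)$ backward arcs.
\end{Thm}

\begin{Thm}[\cite{RRST}]\label{rrst}
For every $k$ there is $t$ such that every digraph without $k$ vertex-disjoint cycles can be made acyclic by deleting at most $t$ vertices.
\end{Thm}

Statements involving $o(\cdot)$ concern sequences of digraphs with $r\to\infty$, and bounds on individual vertices are uniform. When a parameter tends to a limit \emph{slowly}, it does so slowly enough for all earlier $o(\cdot)$ estimates to remain negligible. We omit roundings that do not affect the argument.

\section{Lemmas}\label{lemmas}

Let $G$ be a multidigraph of order $N$. By linear programming duality, there are arc weights $y\ge0$ of total $\nu^*(G)$ such that every cycle has weight at least one. Let $\rho(a,u)$ be the minimum of $1$ and the $y$-distance from $a$ to $u$. Then $\rho$ satisfies the triangle inequality, and $\rho(a,u)+\rho(u,a)\ge1$ for $a\ne u$. For a vertex $a$ and an arc $uv$, put
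\[
c(a,uv)=\rho(a,u)+y(uv)-\rho(a,v)\ge0 .
\]
The next lemma is the basic count. In it, $I=\sum_v|d^+_G(v)-d^-_G(v)|$ is the \emph{imbalance} of $G$.

\begin{lem}\label{count}
Let $H$ be a spanning subdigraph of $G$ without loops or parallel arcs. Then
\[
N(\nu^*(G)+I)\ \ge\ \sum_a\sum_{uv\in A(H)}c(a,uv)\ \ge\ \sum_v\binom{d_H^-(v)+1}{2}.
\]
\end{lem}

\begin{proof}
For fixed $a$, the sum of $c(a,e)$ over all arcs $e$ of $G$ equals $\nu^*(G)+\sum_v(d^+_G(v)-d^-_G(v))\rho(a,v)$. This gives the first inequality. For the second, group the terms by the head $v$. Distinct vertices $a,u\in N_H^-(v)$ satisfy
\begin{equation}\label{pair}
c(a,uv)+c(u,av)\ge\rho(a,u)+\rho(u,a)\ge1,
\end{equation}
because $y(uv)\ge\rho(u,v)$ and $y(av)\ge\rho(a,v)$. In addition, $c(v,uv)\ge1$ for every $u\in N_H^-(v)$.
\end{proof}

\begin{lem}\label{closed}
Let $G$ be an Eulerian digraph with all out-degrees between $0.9r$ and $r$, and let $B\subseteq V(G)$ satisfy $d^+(B)=o(r^2)$. Then $|B|=o(r)$ or $\nu(G[B])\ge r^2/25$.
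\end{lem}

\begin{proof}
If $|B|\le r/2$, then $d^+(B)\ge0.4r|B|$, and so $|B|=o(r)$. Otherwise, split off all vertices outside $B$, creating $o(r^2)$ new arcs. Now delete shortest cycles one at a time. While at least $r|B|/2$ original arcs remain, Lemma \ref{count} gives $\nu^*\ge r^2/8$, so there is a cycle of length at most $8|B|/r$. Initially there are at least $0.89r|B|$ original arcs. Hence we find at least $0.048r^2$ cycles, and only $o(r^2)$ of them use a new arc.
\end{proof}

The next lemma rounds Lemma \ref{count} and describes its near-equality case. Rounding of dense cycle packings goes back to Nutov and Yuster \cite{NY}. We must allow parallel arcs, and we use random sampling in the manner of \cite{AFHRRS}.

\begin{lem}\label{round}
There is an absolute constant $C$ such that the following holds for all fixed $\eps,K>0$ and all sufficiently large $r$. Let $G$ be an Eulerian multidigraph of order $N\le Kr$ with out-degrees at most $r$. Suppose that $G$ contains a spanning digraph $H$ with at least $(1-\eps)rN$ arcs. Then

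\emph{(i)} $\nu(G)\ge(\frac12-C\eps)r^2$;

\emph{(ii)} if $N\ge2r$ and $\nu(G)\le\binom{r+1}{2}$, then $b(H)\le C\sqrt\eps\,Nr^3$.
\end{lem}

\begin{proof}
We may assume that $\eps$ is small and $\nu(G)\le r^2$. Implicit constants below are absolute.

\emph{Reducing multiplicities.} Call the arcs outside $H$ \emph{extra}. Split off consecutive extra arcs, and discard loops, until no vertex has both an extra in-arc and an extra out-arc. At every vertex $v$ with $d^+(v)\ge\sqrt r$, pair the extra in-arcs with distinct random out-arcs, which lie in $H$, and split off these pairs. For given $x$ and $z$, the number of resulting arcs $xz$ is a sum of independent indicators, one for each $v$, with mean at most $\sqrt r$. So we may assume that there are no loops and that all multiplicities are at most $r^{2/3}$. We have lost at most $\eps rN$ arcs of $H$, which changes $b(H)$ by $O(\eps Nr^3)$.

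\emph{Sampling.} Take $p$ from Theorem \ref{kahn} with $\ell=K/\eps$, and let $S$ contain each vertex independently with probability $p$. Obtain $G'$ from $G$ by deleting a maximal family of arc-disjoint digons. Average optimal fractional packings of $G'[S]$ over $S$, and multiply by $p^{-2}$. The result is a fractional packing of $G'$. Any two arcs of a cycle of $G'$ span at least three vertices, so the cycles through two given arcs have total weight at most $p$. The cycles longer than $\ell$ have total weight at most $\eps r^2$. By Theorem \ref{kahn} and Fact \ref{digon},
\[
\mathbb E\,\nu^*(G[S])\le p^2\bigl(\nu(G)+O(\eps r^2)\bigr).
\]
By the inequalities of Chernoff and Chebyshev, the following hold with probability $1-o(1)$. The imbalance of $G[S]$ is $o(r^2)$. The in- and out-degrees of $H[S]$ are at most $\Delta=(1+o(1))pr$. Its order is $N'=(1+o(1))pN$, it has $(1-O(\eps))\Delta N'$ arcs, and $b(H[S])=p^4b(H)+o(r^4)$. Fix such an $S$ with $\nu^*(G[S])\le p^2(\nu(G)+O(\eps r^2))$. Lemma \ref{count}, applied to $G[S]$, now gives (i).

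\emph{Near-equality.} Assume the hypotheses of (ii). From now on, arcs and neighbourhoods refer to $H[S]$, and $c$ refers to $G[S]$. Put $f(uv)=\sum_{a\notin N^-(v)}c(a,uv)$. The terms in (\ref{pair}) account for all but $O(\eps N'\Delta^2)$ of the sum in Lemma \ref{count}. Hence both $\sum_{uv}f(uv)$ and the total excess over $1$ in (\ref{pair}) are $O(\eps N'\Delta^2)$.

Let $\theta=\sqrt\eps$. We claim that all but $O(\theta N'\Delta^2)$ triples $(a,v,w)$ with distinct $a,v\in N^-(w)$ satisfy
\begin{equation}\label{zeroone}
c(a,vw)<\tfrac14\ \text{ if $av$ is an arc},\qquad c(a,vw)>\tfrac34\ \text{ otherwise}.
\end{equation}

Suppose first that $av$ is an arc. We may ignore the triples with $|N^-(v)\cap N^-(w)|<\theta\Delta$. As $N'\ge(2-o(1))\Delta$, at least $\theta\Delta/2$ vertices $x$ then lie outside $N^-(v)\cup N^-(w)$. Each of them satisfies $c(a,vw)\le c(x,av)+c(x,vw)$, by the triangle inequality. Thus $c(a,vw)\le2(f(av)+f(vw))/(\theta\Delta)$. These upper bounds sum to $O(\theta N'\Delta^2)$ over all triples.

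Suppose next that $av$ is not an arc. We may ignore the triples with $d^-(v)<(1-\theta)\Delta$ or $|N^-(w)\setminus N^-(v)|<2\theta\Delta$. There are then at least $\theta\Delta$ vertices $u\in N^-(v)\setminus N^-(w)$, and each satisfies
\[
c(a,vw)+c(a,uv)+c(u,aw)\ge\rho(a,u)+\rho(u,a)\ge1 .
\]
Summed over all such $(a,v,w,u)$, the second and third terms contribute at most $2\Delta\sum f=O(\eps N'\Delta^3)$. This proves (\ref{zeroone}).

Consider vertices of $N^-(w)$ for which (\ref{zeroone}) holds. A digon among them would contradict (\ref{pair}). A non-adjacent pair has excess more than $\frac12$ in (\ref{pair}), so there are $O(\eps N'\Delta^2)$ such pairs in total. A cyclic triangle $auva$ is impossible, since $c(a,uw)+c(u,vw)+c(v,aw)\ge1$. Therefore the in-neighbourhoods contain $O(\theta N'\Delta^3)$ non-transitive triples in total. Reversing all arcs gives the same bound for out-neighbourhoods, and (ii) follows.
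\end{proof}

Let $V_0,V_1,\dots$ be disjoint sets of $q$ vertices, called \emph{blocks}, arranged linearly or cyclically. A \emph{request} consists of a sequence of at least three consecutive blocks, none occurring more than twice, together with a vertex in the first block and a vertex in the last block.

\begin{lem}\label{link}
Let $q$ be large. Suppose that every vertex has at least $0.9q$ out-neighbours in the next block and at least $0.9q$ in-neighbours in the previous block, whenever these blocks exist. Suppose that there are at most $10^{-7}q^2$ requests and that each vertex occurs at most $q/1000$ times as an end. Then the requests can be realized by arc-disjoint trails through the prescribed blocks, using at most $q/400$ in-arcs and $q/400$ out-arcs at each vertex.
\end{lem}

\begin{proof}
Build the trails greedily, never choosing an inner vertex that has already been an inner vertex $q/1000$ times. This forbids at most $q/1000$ vertices of each block. The next inner vertex must be reached by an unused arc, and the last inner vertex must also send an unused arc to the prescribed end. At least $0.7q$ choices always remain.
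\end{proof}

The last lemma is an exact decomposition result. Its proof sets aside a structured subdigraph to absorb the leftover arcs, as is usual in design theory.

\begin{lem}\label{ring}
For all $L$ and $0<\eta<\frac1{10}$ there is an integer $M$ such that the following holds for large $r$. Let $G$ be an Eulerian multidigraph on $\{1,\dots,n\}$, where $M\mid n$ and $(2-o(1))r\le n\le Lr$. Suppose that $G$ differs from $C_n^r$ in $o(r)$ arcs at every vertex. If integers $w(uv)$ satisfy
\begin{equation}\label{adm}
v-u+w(uv)\,n\le n-\eta r\qquad\text{for every arc }uv,
\end{equation}
then $\nu(G)\ge\sum_{uv}w(uv)$.
\end{lem}

\begin{proof}
Increase each $w(uv)$ as far as (\ref{adm}) allows, and call the left side of (\ref{adm}) the \emph{span} of $uv$. Spans lie in $(-\eta r,n-\eta r]$, and the arc $i(i+t)$ of $C_n^r$ has span $t$. As $G$ is Eulerian, the spans sum to $n\sum w(uv)$. It therefore suffices to decompose $G$ into closed trails of total span $n$. Put $\gamma=10^{-9}\eta$.

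\emph{Step 1: long arcs of $C_n^r$.} We partition most of the large spans into groups of bounded size with sum $n$. Start with $t=r$. While $t>\gamma r$, put $k=\lfloor n/t+3/2\rfloor$ and $t'=2n/k-t$. Then $t/4\le t'\le(1-1/k)t$, and the interval $(t',t]$ has midpoint $n/k$. All but $O(1)$ of its integers can be covered by $k$ disjoint intervals of a common odd size $2z+1$ whose centres sum to $n$.

There are $k$ permutations of $\{-z,\dots,z\}$ whose pointwise sum is zero. To see this, use pairs $x,-x$. If $k$ is odd, also use one triple $x,\pi(x),-x-\pi(x)$, where $\pi(x)=x+z$ for $x\le0$ and $\pi(x)=x-z-1$ for $x>0$. These permutations divide the $k$ intervals into $k$-tuples with sum $n$. Now replace $t$ by $t'$ and repeat.

After $O(1)$ rounds we stop at a value $s\in[\gamma r/4,\gamma r]$. Each group defines a cycle of span $n$. The $n$ translates of this cycle decompose the arcs whose spans lie in the group.

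\emph{Step 2: short arcs of $C_n^r$.} Let $h=\lceil n/s\rceil$ and $q=n/(2h)$. As $h$ is bounded, $q$ is an integer for a suitable $M$. We have $h\ge1/\gamma$ and $0\le s-2q\le3\gamma q$. For $1\le i<j\le2q$, let $C_{ij}$ be the cycle visiting, in cyclic order, all vertices congruent to $i$ or $j$ modulo $2q$. These cycles have span $n$ and decompose the arcs of span less than $2q$.

Divide the vertices into consecutive blocks $V_0,\dots,V_{2h-1}$ of size $q$. Let $A$ be the union of those $C_{ij}$ with $i\le q<j$ for which $(j-i)\bmod q$ is at least $q/100$. Then $A$ is $0.99q$-regular, and its arcs go from each block to the next. At most $3\gamma q+O(1)$ spans have not been used in Steps 1 and 2.

\emph{Step 3: the arcs of $G$ outside $A$.} We treat these arcs as follows.

$\bullet$ A cycle from Step 1 or 2 that lies in $G$ but not in $A$ is kept.

$\bullet$ In any other cycle from Step 1, each missing arc has span more than $2q$. We request a path of the same span in $A\cap G$ to replace it.

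$\bullet$ Any other cycle $C_{ij}$ outside $A$ is cut into paths at its missing arcs and at one further vertex. This vertex is chosen at random among those at cyclic distance at least $n/4$ from a fixed missing arc. By Chernoff's inequality, we may assume that each vertex is chosen at most $5\gamma q$ times.

$\bullet$ For each unused span $t$, the arcs of $C_n^r$ of span $t$ are cut into at most $5t$ paths of span at most $0.8n$. These are cut further at the missing arcs.

$\bullet$ Each additional arc of $G$ is regarded as a path by itself.

For each path from the last three items, we request a trail in $A\cap G$ that closes it to total span $n$. There are at most $50\gamma q^2$ requests, and each vertex occurs at most $q/1000$ times as an end. Lemma \ref{link} realizes them all.

\emph{Step 4: the remainder.} The unused arcs form an Eulerian subdigraph $A'$ of $A$ with out-degrees $d(v)\in[0.98q,0.99q]$. The sum of $d$ is the same on all blocks.

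For $1\le j\le2h-1$, choose a bipartite graph $B_j$ between $V_0$ and $V_j$ in which each vertex $v$ has degree $d(v)$. For $j=1$ and $j=2h-1$, take the graph given by $A'$. For other $j$, start with a bipartite multigraph with degrees $q-d(v)$. It has at least $0.01q^2>2(0.02q)^2$ edges, so its multiple edges can be removed by switchings. Let $B_j$ be the bipartite complement of the result.

By Theorem \ref{latin}, the union of $B_j$, $B_{j+1}$ and the graph of $A'$ between $V_j$ and $V_{j+1}$ decomposes into triangles. Starting with an arc $xv_1$ from $V_0$ to $V_1$, follow the triangles $xv_1v_2$, $xv_2v_3$, and so on. This yields a cycle $xv_1\cdots v_{2h-1}x$ of span $n$, and these cycles decompose $A'$.
\end{proof}

\section{Proof of Theorem \ref{large}}\label{proof}

Suppose that there is a sequence of $r$-regular digraphs $D$, of order $n\ge2r+1$, with $r\to\infty$ and $\nu(D)<\binom{r+1}2$.

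A \emph{track} is a sequence $x_1,\dots,x_m$ of vertices with the following two properties. Terms at distance at most $(1-o(1))r$ are distinct. For every $i$, and all but $o(r)$ indices $j$ with $0<|i-j|\le r$, the vertices $x_i$ and $x_j$ are joined by exactly one arc, which goes from the earlier term to the later one.

\begin{clm}\label{track}
For every fixed $L$, the digraph $D$ has a track with at least $Lr$ terms.
\end{clm}

\begin{proof}
Fix a small $\eps>0$ and let $K=3200/\eps^3$. We first find a set $U$ to which Lemma \ref{round} applies. If $n\le Kr$, take $U=V(D)$. Otherwise, delete cycles of length at most $\eps n/r$ as long as possible. This removes at most $\eps rn$ arcs and leaves an Eulerian digraph $D'$. By Theorem \ref{fas}, $D'$ has an ordering with at most $1600r^2/\eps^2$ backward arcs. As $D'$ is Eulerian, at most twice that number of arcs leave any interval. Divide the ordering into intervals of sizes between $Kr$ and $2Kr$. One of them, $U$, spans at least $(1-2\eps)r|U|$ arcs of $D'$.

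Split off the vertices of $D$ outside $U$, apply Lemma \ref{round}(ii) with $H=D[U]$, and let $\eps\to0$ slowly. We obtain a set $U$ with $d^+(U)=o(r|U|)$ such that the in- and out-neighbourhoods of its vertices contain $o(r^3|U|)$ non-transitive triples in total. By Theorem \ref{trans}, for all but $o(|U|)$ vertices $v\in U$ we can order $N^+(v)$ so that all but $o(r^2)$ pairs are joined by a forward arc only. Order the other out-neighbourhoods arbitrarily.

Fix a small $\sigma>0$. Take a random walk $v_0v_1\cdots v_k$ in $D$, where $k=\lceil 2L/\sigma\rceil$ and $v_0$ is uniform in $U$, and put $N_i=N^+(v_i)$. Since $D$ is regular, each $v_i$ takes any given value with probability at most $1/|U|$. Hence, with probability $1-o(1)$, the walk stays in $U$ and the following hold for all $i$.

(a) All but $o(r^2)$ pairs in $N_i$ are joined by a forward arc only.

(b) Up to $o(r)$ vertices, $N_i\cap N_{i+1}$ is the part of $N_i$ after $v_{i+1}$.

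(c) There are $o(r^2)$ arcs $zu$ from $N_{i+1}\setminus N_i$ to $N_i\cap N_{i+1}$.

For (c), note that if $z\ne v_i$, then $\{v_i,v_{i+1},z\}$ is a non-transitive triple in $N^-(u)$. With probability bounded away from zero, each $v_{i+1}$ also has position between $\sigma r$ and $2\sigma r$ in $N_i$. Fix a walk with all these properties.

List $N_0,N_1\setminus N_0,N_2\setminus N_1,\dots$ in their orders. By induction on $i$, using (a)--(c), each $N_i$ agrees up to $o(r)$ terms with an interval of this list in which all but $o(r^2)$ pairs are joined by a forward arc only. Any two terms at distance at most $(1-3\sigma)r$ lie in one of these intervals. Delete the $o(r)$ terms that are repeated within one of the intervals or lie in too many exceptional pairs. Letting $\sigma\to0$ slowly gives a track.
\end{proof}

Call a term of a track \emph{inner} if it is not among the first $r$ or the last $r$ terms. Passing to a subsequence, we are in one of two cases.

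\bigskip
\noindent\textbf{Case 1.} For some fixed $L$, a track with $Lr$ terms has two equal inner terms.

\medskip
Choose inner terms $x_i=x_j$ with $j-i>0$ minimum. Only $o(r)$ terms between them can be within distance $r$ of both, so $j-i\ge(2-o(1))r$. Up to $o(r)$ vertices, both $\{x_{i+1},\dots,x_{i+r}\}$ and $\{x_{j+1},\dots,x_{j+r}\}$ equal $N^+(x_i)$. If $x_{i+s}=x_{j+t}$ with $1\le s,t\le r$, then counting the in-neighbours of this vertex in $N^+(x_i)$ gives $s=t+o(r)$. It follows that the cyclically ordered set $x_i,\dots,x_{j-1}$ induces $C^r_{j-i}$ up to $o(r^2)$ arcs. After deleting $o(r)$ vertices we obtain a cyclically ordered set $R_0$ with $o(r)$ errors at every vertex.

By Lemma \ref{round}(i), $\nu(D[R_0])\ge(\frac12-o(1))r^2$. Lemma \ref{closed} then shows that only $o(r)$ vertices lie outside $R_0$.

Let $\eps=10^{-5}$ and $\eta=\eps^2/100$. A vertex outside $R_0$ is \emph{tame} if it can be inserted into the cyclic order so that all but $\eps r$ of its in-neighbours are among the $r$ preceding vertices, and all but $\eps r$ of its out-neighbours are among the $r$ following vertices. Otherwise it is \emph{wild}. Insert all tame vertices, and identify the resulting cyclically ordered set $R$ with $\mathbb Z_m$. An arc is \emph{normal} if it belongs to $C_m^r$. Every vertex of $R$ has at most $2\eps r$ non-normal arcs in each direction.

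Put $W=\lfloor30\eps r\rfloor+\frac12$. Two vertices of $R$ are \emph{near} if their cyclic distance is less than $W$. For $u,v\in R$, let $\lambda(uv)$ be the representative of $v-u$ in $(-W,m-W)$.

\medskip
\emph{Local cycles.} Let $\K_2$ be the set of digons on near pairs. Let $\K_3$ be a maximal family of triangles with $\lambda$-sum zero that are arc-disjoint from each other and from $\K_2$. Each of these cycles has a non-normal arc, so there are $o(r^2)$ of them. A vertex lies on at most $4\eps r$ members of $\K_2$ and at most $3W$ members of $\K_3$. A random partition of $\K_3$ into $100$ classes gives a subfamily $\K_3'$ of size at least $|\K_3|/100$ that covers each vertex at most $\eps r$ times.

Choose $T\subseteq R_0$ with $|R\setminus T|=o(r)$ so that each vertex of $T$ lies on $o(r)$ members of $\K_2\cup\K_3'$, and so that $|T|$ is divisible by the constant $M$ of Lemma \ref{ring}.

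\medskip
\emph{Wild vertices.} A wild vertex $x$ has $k=r-o(r)$ in-neighbours and $k$ out-neighbours in $T$. Lift them to increasing integer sequences $(u_j)$ and $(v_j)$ with $u_{j+k}=u_j+m$ and $v_{j+k}=v_j+m$. Shift the indices of $(v_j)$ so that the $v_j$ are as large as possible subject to $v_j-u_j\le m-2\eta r$ for all $j$. By maximality, we may assume that $v_1-u_0>m-2\eta r$. Split off the paths $u_jxv_j$, and give the new arcs the values $\lambda=v_j-u_j$. We have
\[
\sum_{j=1}^k(v_j-u_j)=\sum_{j=1}^k(v_j-m-u_0)+\sum_{j=1}^k(u_0-u_{1-j}).
\]
The $j$th terms of the two sums on the right are at least $j-1-2\eta r$ and $j-1$, respectively. As $x$ is wild, in one of these sums the last $\eps r/2$ terms are at least $r$. Each of those terms exceeds its lower bound by at least $\eps r/2$. Hence
\begin{equation}\label{wild}
\sum_{j=1}^k(v_j-u_j)\ge(1+\eps^2/10)r^2 .
\end{equation}
Do this for every wild vertex, and then split off the wild vertices completely in an arbitrary way. This creates $o(r)$ further arcs per wild vertex, and these receive their usual values of $\lambda$. We obtain an Eulerian multidigraph $G$ on $R$. Put $F=\frac1m\sum_{e\in A(G)}\lambda(e)$.

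\begin{clm}\label{flux}
$F\ge\binom{r+1}2-|\K_2|-|\K_3|/100$.
\end{clm}

\begin{proof}
We repeat the count of Lemma \ref{count} with $\lambda$ in place of $y$. Adjacency and neighbourhoods refer to $D[R]$. If $au$ is an arc, put $\rho(a,u)=\lambda(au)$. If $ua$ is an arc and $au$ is not, put $\rho(a,u)=m-\lambda(ua)$. In all other cases, let $\rho(a,u)$ be the representative of $u-a$ in $[0,m)$. For $a\ne u$, the sum $\rho(a,u)+\rho(u,a)$ equals $m$, except on a digon of $\K_2$, where it is zero.

For an arc $uv$ of $G$, define the integer
\[
c(a,uv)=\frac{\rho(a,u)+\lambda(uv)-\rho(a,v)}{m}.
\]
Since $G$ is Eulerian, the sum of all these integers is $mF$. Let $\xi$ be the number of wild vertices. We divide the terms into three classes.

First take the new arcs $uv$. We have $\sum_ac(a,uv)=\lambda(uv)+g(u)-g(v)$, where $g(u)=\frac1m\sum_a\rho(a,u)$. Here $g(u)=m/2+o(r)$ for $u\in T$, and $g(u)=O(r)$ for every $u$. By (\ref{wild}), the new arcs contribute at least $\xi r^2$.

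Next take the original arcs $uv$ with $a\in N^-(v)\cup\{v\}$. As in (\ref{pair}), every pair $\{a,u\}\subseteq N^-(v)\cup\{v\}$ contributes $(\rho(a,u)+\rho(u,a))/m$. A pair lies in at most $r+1$ such sets, and at most $\xi r$ arcs enter $R$ from wild vertices. So this class contributes at least
\[
m\binom{r+1}2-\xi r^2-(r+1)|\K_2| .
\]

Finally take the original arcs $uv$ with $a\notin N^-(v)\cup\{v\}$. Call an ordered pair $(a,v)$ of distinct vertices \emph{flawed} if $av$ is not an arc and $\rho(a,v)<2W$. Let $\phi$ be the number of flawed pairs. For each of them, at least $r/2$ normal arcs $uv$ start more than $W$ places before $a$, and these have $c(a,uv)=1$.

Suppose that a term of this class is negative, and put $t=\rho(a,u)+\lambda(uv)$. Since $t>-2W$ and $\rho(a,v)<m+W$, the term equals $-1$ and $t=\rho(a,v)-m<W$. Thus $\rho(a,u)<2W$, and $a,u,v$ are pairwise within cyclic distance $2W$. If $au$ is not an arc, then $(a,u)$ is flawed. If $va$ is not an arc, then $\rho(v,a)=-t$, and $(v,a)$ is flawed. Otherwise $auva$ is a triangle with $\lambda$-sum zero, so it shares an arc with a member of $\K_2\cup\K_3$. Hence this class contributes at least
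\[
(r/2-10W)\phi-40W(|\K_2|+|\K_3|).
\]
The claim follows, since $10W\le r/2$, $r+1+40W\le m$ and $40W\le m/100$.
\end{proof}

Delete the cycles of $\K_2\cup\K_3'$ from $G$, as well as any loops in $R\setminus T$. This does not change $F$. We now split off $R\setminus T$, adding the values of $\lambda$ along the paths.

At a vertex $v\in R\setminus T$, call an arc \emph{good} if it is an original normal arc with its other end in $T$. In each direction, $v$ has at least $r-8\eps r$ good arcs and at most $3\eps r$ other arcs. Pair each of the other arcs with a good arc of the opposite direction having $\lambda\le11\eps r$. Pair the remaining good in-arcs, in increasing order of $\lambda$, with the remaining good out-arcs, in decreasing order. Every arc created in this way has
\[
\lambda\le\max\{m-W+22\eps r,\ r+11\eps r+1\}\le m-2\eta r .
\]

The resulting multidigraph on $T$ differs from $C^r_{|T|}$ in $o(r)$ arcs at each vertex. Represent $R$ by $\{1,\dots,m\}$ and put $w(uv)=(\lambda(uv)-v+u)/m$. These integers sum to $F$. Renumbering $T$ consecutively moves each vertex by $o(r)$ places, so (\ref{adm}) holds. Lemma \ref{ring} and Claim \ref{flux} give
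\[
\nu(D)\ge F+|\K_2|+|\K_3'|\ge\binom{r+1}2,
\]
a contradiction.

\bigskip
\noindent\textbf{Case 2.} There is a track with $m$ distinct terms, where $m/r\to\infty$ slowly.

\medskip
Identify the terms with consecutive integers, and call an arc $ij$ \emph{normal} if $0<j-i\le r$. All intervals below consist of inner terms. Each of their vertices has $o(r)$ non-normal arcs and lacks $o(r)$ normal arcs. Put $\eta=10^{-6}$, and let $\omega\to\infty$ slowly.

Given an interval $S$ with $3r\le|S|\le9r$, let $Q(S)$ be the union of the consecutive intervals
\[
X,\ P^-,\ T^-,\ F^-,\ S,\ F^+,\ T^+,\ P^+,
\]
where $|X|=\omega r$, $|P^\pm|=2r$, $|T^\pm|=r$ and $|F^\pm|=2\eta r$. Put $T=T^-\cup T^+$. A \emph{cut for $S$} is a set $Y$ with $S\subseteq Y\subseteq V(D)\setminus T$.

\begin{clm}\label{flow}
Let $\K$ be a family of arc-disjoint cycles that avoid $Q(S)$ and cover each vertex at most $r/20$ times. Let $G$ be obtained from $D$ by deleting their arcs, and let $Y$ be a cut for $S$ with $d_G^+(Y)$ minimum. Put $B=Y\setminus(F^-\cup S\cup F^+)$. Then

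\emph{(i)} $|B|=o(r)$, and each vertex of $B$ is joined to $S$ by at least $0.9r$ arcs;

\emph{(ii)} $\nu(D)\ge|\K|+d_G^+(Y)$.
\end{clm}

\begin{proof}
Call a normal arc \emph{plain} if both its ends lie in $Q(S)$. Let $z\to\infty$ slowly. Obtain $G_0$ from $G$ by deleting the plain arcs $ij$ from $P^-$ to $T^-$ with $i\not\equiv j\pmod z$.

Let $Y_0$ be any minimum cut for $S$ in $G_0$. Its value is at most $d^+_G(S)=(\frac12+o(1))r^2$. The plain arcs within $S\cup F^+\cup T^+$ contain $(\frac12-o(1))r^2$ arc-disjoint paths from $S$ to $T^+$. So only $o(r^2)$ other arcs of $G_0$ leave $Y_0$.

Each vertex of $X\cup P^-$ has at least $r/(2z)$ plain out-arcs in $G_0$. Hence $|Y_0\cap(X\cup P^-)|<r/(10z)$, for otherwise the last $r/(10z)$ vertices of this set would send $r^2/(25z^2)$ arcs out of $Y_0$. A vertex of $Y_0\cap P^-$ would then send more arcs out of $Y_0$ than it receives from $Y_0$, contrary to minimality. Thus $Y_0\cap P^-=\emptyset$, and $Y_0$ has the same value in $G$ as in $G_0$. It follows that $Y$ is also a minimum cut in $G_0$, and we may take $Y_0=Y$.

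(i) The arcs from $B$ to $Y\setminus B$ are non-normal, so $d_G^+(B)=o(r^2)$. Suppose that $G[B]$ has $r^2/25$ arc-disjoint cycles. Delete them, and split off all vertices outside $X$. As $|B\cap X|=o(r)$, Lemma \ref{round}(i) gives another $(\frac12-o(1))r^2$ cycles, a contradiction. So $|B|=o(r)$ by Lemma \ref{closed}. By minimality, each $v\in B$ is joined to $Y$ by at least $d_G^+(v)\ge0.95r$ arcs, and (i) follows.

(ii) We turn $Q(S)\setminus X$ into a multidigraph to which Lemma \ref{ring} applies. Call the vertices of $S\cup T$ \emph{terminals}. By Menger's theorem, $G_0$ contains $d_G^+(Y)$ arc-disjoint paths from $S$ to $T$ with no inner terminal. We call them \emph{flow paths}. Decompose the other arcs of $G$ into cycles without terminals, which we discard, and trails that start and end at terminals and have no inner terminal. None of these trails goes from $S$ to $T$.

In every path or trail with a non-plain arc, split off the part from its first non-plain arc to its last one. For a flow path ending in $T^-$, let this part continue to the end of the path. We obtain an Eulerian multidigraph on $Q(S)$.

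The plain arcs lost in this process form increasing paths. Such a path in $F^\pm$ or $P^+$ is preceded by a non-normal arc. One starting in $X\cup P^-$ is followed by a non-normal arc, or is the end of one of the $o(r^2)$ flow paths to $T^-$. Hence there are $o(r^2)$ such paths. For any $\theta>0$, each has at most $|Q(S)|/(\theta r)$ arcs $ij$ with $j-i>\theta r$, and there are at most $\theta r|Q(S)|$ shorter plain arcs altogether. So $o(r^2)$ plain arcs are lost. No terminal loses a plain arc, except that a vertex of $T^-$ may lose up to $r/z$.

Split off, along the chosen paths and trails, the $o(r)$ vertices of $F^\pm$ that have lost too many arcs. Now define
\[
w(uv)=\begin{cases}
1&\text{if }u\in S\text{ and }v\in F^+\cup T,\\
-1&\text{if }u\in F^+\text{ and }v\in F^-\cup S,\\
0&\text{otherwise.}
\end{cases}
\]
A flow path now has all its inner vertices in $F^+$, and so has total weight $1$. A trail from $S$ to $S$ has its inner vertices first in $F^+$ and then in $F^-$, and has total weight $0$. A trail starting in $T$ uses only increasing arcs after it reaches $F^+$, and also has weight $0$. Hence the weights sum to $d_G^+(Y)$. Moreover, no arc goes from $S\cup F^+$ to $X\cup P^-\cup P^+$. So vertices of the latter set can be split off arbitrarily without changing the total weight.

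It remains to join the end of $P^+$ to the beginning of $P^-$. Regard $P=Q(S)\setminus X$ as cyclically ordered, and consider the $\binom{r+1}2$ arcs $uv$ of $C^r_{|P|}$ with $u\in P^+$ and $v\in P^-$. Up to a total error of $o(r^2)$, the number of these arcs at $u$ equals the number of present arcs from $u$ to $X$, and their number at $v$ equals the number of present arcs from $X$ to $v$. So to all but $o(r^2)$ of the pairs $uv$ we can assign their own arcs $ux$ and $x'v$ with $x,x'\in X$.

Form an auxiliary multidigraph on $X$ from the remaining plain arcs and one arc $x'x$ for each such pair. Adding $o(r^2)$ further arcs makes it Eulerian with out-degrees at most $r$. By Lemma \ref{round}(i), it has $(\frac12-o(1))r^2$ arc-disjoint cycles. Since the plain arcs form an acyclic digraph, all but $o(r^2)$ of these cycles consist of a single arc $x'x$ and a plain path from $x$ to $x'$. Split off the corresponding paths $ux\cdots x'v$, and then split off $X$ completely.

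The resulting multidigraph differs from $C_{|P|}^r$ in $o(r^2)$ arcs, and in $o(r)$ arcs at each remaining vertex outside $P^\pm$. After splitting off $o(r)$ further vertices of $P^\pm$, it satisfies the hypotheses of Lemma \ref{ring}. Number its vertices in the order $F^+,T^+,P^+,P^-,T^-,F^-,S$. Both $F^-$ and $F^+$ still have more than $\eta r$ vertices, so (\ref{adm}) holds. Lemma \ref{ring} gives $\nu(G)\ge d_G^+(Y)$.
\end{proof}

\begin{clm}\label{cut}
Let $Y$ be a cut for $S$ with $|Y\setminus(F^-\cup S\cup F^+)|=o(r)$. Put $O=V(D)\setminus Y$ and $p=\nu(D[Y])$. Let $R\subseteq S$ be an interval of size $3r$, and let $S^<$ and $S^>$ be the parts of $S$ before and after $R$. Then
\[
d_D^+(Y)\ge\binom{r+1}2-1000p+e(S^<,O)+e(O,S^>).
\]
\end{clm}

\begin{proof}
Divide $S$ into at most $900$ consecutive blocks of size $q=r/100$. Fix a block $V_j$ other than the first and the last. In $D[Y]$, take a maximum family of arc-disjoint paths from the later blocks to the earlier blocks, with no inner vertex in $S\setminus V_j$. Each path has a non-normal arc at a vertex of $F^-\cup S\cup F^+$, so there are $o(r^2)$ of them. Each vertex is an end of at most $2\eta r+o(r)<q/1000$ paths, and no path uses an arc from a block to the next block. By Lemma \ref{link}, the paths extend to arc-disjoint closed trails in $D[Y]$. Hence there are at most $p$ of them.

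By Menger's theorem, there is a set $U_j\subseteq Y$ that contains the later blocks, avoids the earlier blocks, and sends at most $p$ arcs to $Y\setminus U_j$. Replace each $U_j$ by $\bigcap_{i\le j}U_i$. The sets are now nested, and altogether at most $900p$ arcs of $D[Y]$ leave one of them. Also $|U_j\setminus U_{j+1}|\le3q$ and $|U_j\setminus U_{j+5}|\ge4q$.

Take $V_j$ in the middle of $R$, and consider $U_{j-5}\setminus U_j$ and $U_j\setminus U_{j+5}$. Let $J$ be the one with fewer non-adjacent pairs, say $\gamma$ of them, and let $J'$ be the other. Deleting at most $3p$ arcs destroys all digons and triangles in $J$. By Theorem \ref{fas}, $J$ has an ordering with at most $\gamma+6p$ backward arcs.

Suppose that $J$ precedes $J'$. Choose $i$ with $r-4q\le|U_j\setminus U_i|\le r$, and extend $U_j\setminus U_i$ to a set $Z$ of size $r$ by adding a final segment of $J$. Put $A_2=U_i$ and $A_1=Y\setminus(Z\cup A_2)$. If $J$ follows $J'$, make the symmetric choice, using an initial segment of $J$. In both cases $Y$ is partitioned into $A_1,Z,A_2$ with $S^<\subseteq A_1$, $J'\subseteq Z$ and $S^>\subseteq A_2$, and
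\[
\beta:=e(Z,A_1)+e(A_2,Z\cup A_1)\le\gamma+906p .
\]
The set $Z$ contains at least $\gamma$ non-adjacent pairs and at most $p$ digons. Hence $d^+(Z)\ge r^2-\binom r2+\gamma-p$. Finally, equally many arcs enter and leave $A_2$, and therefore
\[
d^+(Y)=d^+(Z)-\beta+e(A_1,A_2)+e(A_1,O)+e(O,A_2).
\]
The claim follows.
\end{proof}

We now finish Case 2. Choose intervals $S_0,\dots,S_k$ of size $9r$, where $k=10^5$, with the sets $Q(S_i)$ pairwise disjoint. Let $Y_i$ be a cut for $S_i$ with $d_D^+(Y_i)$ minimum and, subject to this, with $|Y_i|$ minimum. By Claim \ref{flow}(i), $Y_i$ avoids $Q(S_j)$ for $j\ne i$. Since $D$ is Eulerian,
\[
d^+(Y_i\setminus Y_j)+d^+(Y_j\setminus Y_i)\le d^+(Y_i)+d^+(Y_j).
\]
So the choice of the cuts makes them pairwise disjoint. We may assume that $p=\nu(D[Y_0])$ is the smallest of the numbers $\nu(D[Y_i])$.

Let $R$ be the middle third of $S_0$, and let $h$ be the number of vertices outside $Y_0$ that are joined to $R$ by at least $0.9r$ arcs. Then at least $0.45rh$ arcs go from $R$ to the complement of $Y_0$, or at least that many go the other way. Apply Claim \ref{cut} with the last or the first third of $S_0$, respectively. Together with Claim \ref{flow}(ii), this gives
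\[
\binom{r+1}2>\nu(D)\ge d^+(Y_0)\ge\binom{r+1}2-1000p+0.45rh .
\]
Hence $rh\le2300p$.

The sets $Y_1,\dots,Y_k$ contain $kp$ arc-disjoint cycles. Partitioning these cycles at random into $30$ classes, we find a subfamily $\K$ with $|\K|\ge3300p$ that covers each vertex at most $r/20$ times. Apply Claim \ref{flow} to the interval $R$ and the family $\K$, obtaining $G$ and $Y$. By Claim \ref{flow}(i), $|Y\setminus Y_0|\le h$. The cycles of $\K$ avoid $Y_0$, so Claim \ref{cut}, applied to the cut $Y\cap Y_0$ for $R$, gives
\[
d_G^+(Y)\ge d_D^+(Y\cap Y_0)-rh\ge\binom{r+1}2-3300p .
\]
Thus $\nu(D)\ge|\K|+d_G^+(Y)\ge\binom{r+1}2$. This contradiction proves Theorem \ref{large}.\qed

\section{Proof of Theorems \ref{frac} and \ref{fixed}}\label{rest}

\noindent\textbf{Proof of Theorem \ref{frac}.} Apply Lemma \ref{count} with $G=H=D$, for which $I=0$.\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{fixed}.} Fix $r\ge1$, and suppose that there are counterexamples $D$ of arbitrarily large order. By Theorem \ref{rrst}, each has an ordering with a bounded number of backward arcs. Passing to a subsequence, we may assume that this number is a constant $\tau$.

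Take $\nu(D)$ arc-disjoint cycles. They cover all arcs, because $D$ is Eulerian. Deleting the backward arcs breaks them into $\tau$ increasing paths, which we call \emph{strands}. Following the cycles from strand to strand defines a permutation of the strands with $\nu(D)$ orbits. The \emph{type} of a vertex is the set of the $r$ strands through it.

Consider sequences of intervals of the ordering that contain no end of a backward arc and whose sizes tend to infinity. Passing to a subsequence again, choose such an interval $I$ containing as few types as possible. Divide $I$ into $2\tau$ nearly equal subintervals. For large order, minimality implies that every type occurring in $I$ occurs in each subinterval.

Join two strands if they meet in $I$. Let $\mathcal S$ be the component of this graph that contains some type occurring in $I$. At least $2\tau\ge r$ vertices of $I$ have their type contained in $\mathcal S$; let $Z$ consist of the first $r$ of them. At least $r^2-\binom r2=\binom{r+1}2$ arcs leave $Z$, and they lie on distinct strands of $\mathcal S$. Hence $|\mathcal S|>\nu(D)$, and two strands $s,s'\in\mathcal S$ lie in the same orbit.

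Let $s=s_0,s_1,\dots,s_k=s'$ be a path in $\mathcal S$. Then
\[
(s\ s')=(s_0\ s_1)(s_1\ s_2)\cdots(s_{k-1}\ s_k)\cdots(s_1\ s_2)(s_0\ s_1).
\]
For the $i$th factor, choose a common vertex of its two strands in the $i$th subinterval, and exchange their continuations at that vertex. The effect is to multiply the permutation by $(s\ s')$, which splits one orbit into two. Thus $D$ decomposes into $\nu(D)+1$ closed trails, a contradiction.\qed

\section{Remark}\label{remark}

Theorems \ref{frac} and \ref{main} are sharp for all $n>r$. Number the vertices of $C_n^r$ as $1,\dots,n$. Exactly $\binom{r+1}{2}$ arcs go from a larger vertex to a smaller one, and every cycle uses one of them. Hence $\nu(C_n^r)\le\nu^*(C_n^r)\le\binom{r+1}{2}$.

Our proof does not decide Conjecture \ref{conj} for digraphs of order less than $n_0$. Since Theorem \ref{frac} does not require regularity, it suggests the following stronger statement.

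\begin{conj}
Every Eulerian digraph $D$ of order $n$ satisfies $\nu(D)\ge\frac1n\sum_v\binom{d^-(v)+1}{2}$.
\end{conj}

\end{document}
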